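# Two islands and a unique optimal shape in the parabolic Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_tu=\Delta u+\xi u$ on $\mathbb Z^d$ with $u(0,\cdot)=\delta_0$ and an i.i.d. potential whose upper tail is double-exponential or heavier. Gärtner, König and Molchanov proved that, almost surely, $t^{o(1)}$ islands carry the total mass, provided that a certain variational problem has a unique solution. We prove this uniqueness for every value of the parameter, and we reduce the number of islands to two, which is optimal. We also weaken the assumptions on the potential, whose distribution need not even be continuous.

## 1. Introduction and main results

### 1.1. Main objective

Let $\xi=(\xi(x))_{x\in\mathbb Z^d}$ be a real-valued i.i.d. field and $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$. We consider the Feynman–Kac solution of
$$\partial_tu=\Delta u+\xi u,\qquad u(0,\cdot)=\delta_0,$$
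and its total mass $U(t)=\sum_xu(t,x)$. The question is how many regions of the lattice are needed to carry $U(t)$ at all large times, and what they look like.

Gärtner, König and Molchanov [7, Theorem 1.2] showed that $t^{o(1)}$ islands suffice almost surely, and identified the shapes of $\xi$ and $u$ on them. They assumed uniqueness of the optimal shape, which Gärtner and den Hollander [6] had proved for large values of the tail parameter $\varrho$.

Biskup, König and dos Santos [3] obtained concentration on one island *in probability*, for finite $\varrho$. They assume that $\log\log(1/\mathrm{Prob}(\xi(0)>r))$ has a derivative tending to $1/\varrho$, and they restrict the lower tail. They state the almost sure two-island theorem as an expectation, and uniqueness for all $\varrho$ as a conjecture. Concentration on one site in probability is known for exponential and Weibull potentials [5, 10, 11]. An almost sure two-site theorem was proved for Pareto potentials by König, Lacoin, Mörters and Sidorova [9].

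We settle both questions left open in [3], under hypotheses weaker than those of [3] and [7].

### 1.2. Assumptions

Put $\psi(s)=\min\{r:\mathrm{Prob}(\xi(0)>r)\le e^{-s}\}$ for $s>0$. We realize the potential as $\xi=\psi\circ\eta$, where $\eta$ is an i.i.d. field of exponential variables with mean one.

**Assumption (T).** *For some $\varrho\in(0,\infty]$,*
$$\lim_{s\to\infty}[\psi(cs)-\psi(s)]=\varrho\log c,\qquad c\in(0,1).\tag{1.1}$$
*All moments of $\xi^+(0)$ are finite. If $d=1$, then $\log(1+\xi^-(0))$ is integrable.*

Assumption (F) of [7] asks in addition that the distribution be continuous and, if $\varrho=\infty$, that $\psi(s+\log s)-\psi(s)\to0$. It forces $\psi(s)=o(s)$, so the moment condition is then automatic. Unlike (F), Assumption (T) admits all Weibull laws and the lognormal, Poisson and geometric laws. The case $\varrho=0$ is not treated here.

Throughout, $|\cdot|$ is the maximum norm on $\mathbb Z^d$, $B_R(z)=\{x:|x-z|\le R\}$, $B_R=B_R(0)$ and $h_t=\max_{B_t}\xi$.

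### 1.3. The optimal shape

For $V:\mathbb Z^d\to[-\infty,\infty)$, let $\lambda(V)$ be the top of the spectrum of $\Delta+V$, and let $\lambda_D(V)$ be its Dirichlet version in $D$. For $\varrho<\infty$ put $\mathcal L(V)=\sum_xe^{V(x)/\varrho}$ and
$$-\chi=\sup\{\lambda(V):\mathcal L(V)\le1\}.\tag{1.2}$$
The supremum is attained [7, Lemma 3.2]. Our first result says that Assumption (M) of [7] always holds.

**Theorem 1.1.** *For every $d\ge1$ and $\varrho\in(0,\infty)$, the maximizer in (1.2) is unique up to shifts. It can be centered so that $V_\varrho(x)=\sum_{i=1}^df_\varrho(x_i)$, where $f_\varrho$ is even and strictly decreasing on $\mathbb N_0$.*

The principal eigenfunction of $\Delta+V_\varrho$ with value one at the origin is $w_\varrho=e^{(V_\varrho-V_\varrho(0))/(2\varrho)}\in\ell^1$; see [7, Section 3]. For $\varrho=\infty$ we put $\chi=2d$, $w_\infty=\delta_0$, $V_\infty(0)=0$, and $V_\infty=-\infty$ elsewhere.

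Under (F), it is known from [8] (see [7, (1.11), (1.12)]) that almost surely
$$h_t=\psi(d\log t)+o(1),\qquad t^{-1}\log U(t)=h_t-\chi+o(1).\tag{1.3}$$

### 1.4. The two-island theorem

**Theorem 1.2.** *Let Assumption (T) hold. There are random sets $\Gamma_t^*\subset\mathbb Z^d$ and probability weights $\alpha_t$ on $\Gamma_t^*$ with the following properties. Almost surely, as $t\to\infty$:*

(i) *$1\le|\Gamma_t^*|\le2$ for all large $t$, and*
$$\sum_{x\in\mathbb Z^d}\Big|\frac{u(t,x)}{U(t)}-\sum_{y\in\Gamma_t^*}\alpha_t(y)\frac{w_\varrho(x-y)}{\|w_\varrho\|_1}\Big|\longrightarrow0;$$

(ii) *the points of $\Gamma_t^*$ are at distance $t^{1+o(1)}$ from the origin and from each other;*

(iii) *$\xi(y+x)-\xi(y)\to V_\varrho(x)-V_\varrho(0)$ for each $x$, uniformly in $y\in\Gamma_t^*$; under (F), moreover, $\Gamma_t^*\subset B_{t\log^2t}$ eventually and $\xi(y)-h_t\to V_\varrho(0)$;*

(iv) *$u(t,y+x)/u(t,y)\to w_\varrho(x)$ for each $x$, uniformly in $y\in\Gamma_t^*$;*

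(v) *$\liminf_{t\to\infty}\max_y\alpha_t(y)=1/2$.*

*Furthermore, $\mathrm{Prob}(|\Gamma_t^*|=1)\to1$.*

Assertions (i)–(iv) contain all conclusions of [7, Theorem 1.2]. By (v), the number two cannot be lowered.

## 2. Strategy of the proof

A small $\varepsilon>0$ will be fixed in Section 4. The scale $L$ runs through the powers of two, and $r=\lfloor\log^2L\rfloor$. Whenever a time $t$ is present, $L$ is determined by
$$t^{1+\varepsilon/8}\le L<2t^{1+\varepsilon/8}.$$
For each $L$ we shall construct random sets $\Gamma^+\subset\Gamma\subset B_L$ and, for $z\in\Gamma$, an affine function $\ell_z(\tau)=\tau\mu_z-c_z$. Its slope is essentially a local eigenvalue, and $c_z$ is the cost of reaching $z$.

Let $\lambda_z$ and $\phi_z$ be the principal Dirichlet eigenvalue and eigenfunction of $\Delta+\xi$ in $B_r(z)$, with $\phi_z(z)=1$. Define
$$\Gamma_t^*=\{z\in\Gamma^+:u(t,z)\ge U(t)/L\},$$
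and let $\alpha_t(z)$ be proportional to $u(t,z)$. The positive constants $c,C$ do not depend on $L$ and may change from line to line.

**Proposition 2.1.** *Almost surely, for large $t$, we have $|\Gamma|\le L^{1/4}$, the boxes $B_r(z)$, $z\in\Gamma$, are disjoint, $\phi_z(x)\le Ce^{-c|x-z|}$ for $z\in\Gamma^+$, and*
$$\Big\|u(t,\cdot)-\sum_{z\in\Gamma^+}u(t,z)\phi_z\Big\|_1\le L^{-2}U(t).\tag{2.1}$$

**Proposition 2.2.** *Almost surely, for large $t$, $|\ell_z(t)-\log U(t)|\le\sqrt L$ for all $z\in\Gamma_t^*$.*

**Proposition 2.3.** *For large $L$, the probability that for some $\tau\in\mathbb R$ three sites of $\Gamma$ have values $\ell_z(\tau)$ within $2\sqrt L$ of each other is at most $L^{-c}$. For each deterministic $\tau$, the same bound holds for two sites.*

**Proposition 2.4.** *Almost surely, assertions (ii) and (iii) hold, and $\|\phi_z(z+\cdot)-w_\varrho\|_1\to0$ uniformly in $z\in\Gamma_t^*$.*

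The main point is Proposition 2.3. Under (T), the eigenvalues $\lambda_z$ need not have a density. We therefore separate the competing islands by their *positions*, showing that the travel cost has thin level sets.

**Proof of Theorem 1.2.** Propositions 2.2 and 2.3 and the Borel–Cantelli lemma give $|\Gamma_t^*|\le2$ eventually. They also give $\mathrm{Prob}(|\Gamma_t^*|\ge2)\to0$.

The terms in (2.1) with $z\notin\Gamma_t^*$ have total mass at most $CL^{-3/4}U(t)$. By Proposition 2.4,
$$u(t,\cdot)=\sum_{z\in\Gamma_t^*}u(t,z)w_\varrho(\cdot-z)+o(U(t))\quad\text{in }\ell^1.$$
Comparing total masses yields (i). Dividing (2.1) by $u(t,y)\ge U(t)/L$ yields (iv).

If (v) fails, then for all large $t$ some $Z_t\in\Gamma_t^*$ has weight at least $1/2+\gamma$, with $\gamma>0$ fixed. For some fixed $R'$, the box $B_{R'}(Z_t)$ then carries more than half of the mass. Since $u(t,x)/U(t)$ is continuous in $t$, we get $|Z_{t'}-Z_t|\le2R'$ for $t'$ near $t$. By (iv) and Theorem 1.1, for all large $t$ the site $Z_t$ is the strict maximum of $u(t,\cdot)$ in $B_{2R'}(Z_t)$. Hence $Z_t$ is locally constant, and so constant. This contradicts (ii). ∎

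Section 3 proves Theorem 1.1. Section 4 constructs $\Gamma$, and Section 5 proves Propositions 2.1 and 2.2. Propositions 2.3 and 2.4 are proved in Sections 6 and 7.

## 3. Uniqueness of the optimal shape

This section is deterministic, and its notation is local. We describe the decaying solutions of the Euler–Lagrange equation by holomorphic self-maps of the upper half-plane. A winding argument then shows that a solution which is not symmetric about a site has two unstable directions, whereas an optimizer has only one.

### 3.1. Reduction to a difference equation

By [7, (3.21)], the maximizers of (1.2) are the functions $\varrho\log p$, where $p$ minimizes $I+\varrho J$ among probability measures. Here
$$I(p)=\sum_{\{x,y\}:x\sim y}\big(\sqrt{p(x)}-\sqrt{p(y)}\big)^2,\qquad J(p)=-\sum_xp(x)\log p(x),$$
and the minimum is $\chi$. A minimizer is positive: moving mass $\epsilon^2$ to an empty site next to its support gains order $\epsilon$ and costs $O(\epsilon^2|\log\epsilon|)$.

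We recall the reduction to $d=1$ from [6]. Let $p_1$ be the first marginal of $p$, and let $p^n$ be the conditional law of the other coordinates. Then
$$J(p)=J(p_1)+\sum_np_1(n)J(p^n),\qquad I(p)\ge I(p_1)+\sum_np_1(n)I(p^n).$$
The inequality is Cauchy–Schwarz, and for positive $p$ equality holds exactly when $p^n$ does not depend on $n$. So every minimizer is a product of one-dimensional minimizers.

Let $d=1$, $\kappa=2\varrho$, and let $p$ be a minimizer. Take $v$ proportional to $\sqrt p$ with $\varrho\log\|v\|_2^2=\chi-2$. The nonnegative functional $\|v\|_2^2[(I+\varrho J)(v^2/\|v\|_2^2)-\chi]$ vanishes at $v$. Its first variation gives
$$v_{n+1}+v_{n-1}=W_nv_n,\qquad W_n=-\kappa\log v_n,\tag{3.1}$$
where $W_n\to\infty$ as $|n|\to\infty$. Its second variation shows that
$$\mathfrak q(y)=\sum_n(W_n-\kappa)y_n^2-2\sum_ny_ny_{n+1}$$
is nonnegative for finitely supported $y\perp v$. By truncation,
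$$\mathfrak q\text{ is not negative definite on any plane of sequences with }\textstyle\sum_n|W_n|y_n^2<\infty.\tag{3.2}$$

### 3.2. The stable manifold

Write $\mathbb C_\pm$ for the open upper and lower half-planes.

**Lemma 3.1.** *There are holomorphic functions $T,Q$ on $\mathbb C\setminus(-\infty,2]$ which map $\mathbb C_+$ into itself, satisfy $T(x)\ge x$ and $Q(x)\ge x-1$ for $x>2$, and solve*
$$T(z)=z+\kappa\log Q(T(z)),\qquad Q(z)=z-\frac1{Q(T(z))}.\tag{3.3}$$

**Proof.** Start with $T_0(z)=z$ and $Q_0(z)=z-1$. Define $T_{k+1},Q_{k+1}$ by inserting $T_k,Q_k$ on the right of (3.3). Inductively, these functions are real and increasing on $(2,\infty)$, increase there with $k$, and have imaginary part at least $\operatorname{Im}z$ on $\mathbb C_+$. For $x>2$ we have $Q_k(x)\le x$. Hence $T_k(x)$ is bounded by the root $\tau>x$ of $\tau=x+\kappa\log\tau$. All the functions omit $(-\infty,1]$, so the theorems of Montel and Vitali give locally uniform limits. ∎

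Put
$$m(z)=z-Q(z)=\frac1{Q(T(z))}=e^{(z-T(z))/\kappa},\qquad S(z)=z-\kappa\log Q(z).$$
Then $S\circ T$ is the identity. The imaginary part of $\kappa\log Q$ is positive and bounded on $\mathbb C_+$. Its Nevanlinna representation therefore has no linear term, and its measure is $\nu(ds)=\frac\kappa\pi\arg Q(s+i0)\,ds$. With $\Phi(z)=\int|z-s|^{-2}\nu(ds)$, we obtain
$$\frac{S(z)-S(z')}{z-z'}=1-\int\frac{\nu(ds)}{(z-s)(z'-s)},\qquad\operatorname{Im}S(z)=(1-\Phi(z))\operatorname{Im}z.\tag{3.4}$$
Let $\mathcal D=\{z\in\overline{\mathbb C}_+:\Phi(z)\le1\}$. This set is closed by Fatou's lemma. Our use of it is modeled on Biane's analysis of free convolution [1].

**Lemma 3.2.** (i) *$T,Q,m$ extend continuously to $\overline{\mathbb C}_+$, and $T$ is a homeomorphism onto $\mathcal D$ with inverse $S$. As $z\to\infty$ in $\overline{\mathbb C}_+$,*
$$m(z)=O(1/|z|),\quad T(z)=z+\kappa\log|z|+O(1),\quad S(z)=z-\kappa\log|z|+O(1).\tag{3.5}$$

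(ii) *There is $a\in\mathbb R$ such that $T(x),Q(x)\in\mathbb C_+$ and $m(x)\in\mathbb C_-$ for $x<a$. On $[a,\infty)$ these functions are real, $T(x)>x$, and $m$ is positive and nonincreasing.*

(iii) *Put $z_*=T(a)$ and $b=\inf\{x\ge a:Q(x)>0\}$. Then $b<z_*$, and $\nu$ is carried by $(-\infty,b]$. Moreover $S'<0$ on $(b,z_*)$ and $S'>0$ on $(z_*,\infty)$, with $S(z_*)=a$.*

**Proof.** (i) By Cauchy–Schwarz, the representation defines $S$ on all of $\mathcal D$. For distinct $z,z'\in\mathcal D$, the integral in (3.4) has modulus less than one; equality would force $z=\bar z'$, since $\nu$ has no atoms. Thus $S$ is continuous and injective on $\mathcal D$ and increasing on $\mathcal D\cap\mathbb R$, and $\kappa\log Q$ is 1-Lipschitz on $\mathcal D$.

If $z\in\mathcal D$, then $z+i\in\mathcal D$ and $|m(z+i)|\le1$. Hence $\kappa\log Q(z)=\kappa\log|z|+O(1)$ at infinity in $\mathcal D$, so $S:\mathcal D\to\overline{\mathbb C}_+$ is proper. Its image contains $\mathbb C_+$, because $T(\mathbb C_+)\subset\mathcal D$ by (3.4). It is therefore a homeomorphism. The remaining claims follow from $m=e^{(z-T)/\kappa}$.

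(ii) Let $\mathcal A=\{x\in\mathbb R:T(x)\in\mathbb R\}$, a closed set containing $[2,\infty)$. For real $x\notin\mathcal A$ we have $m(x)\in\mathbb C_-$ and $Q(x)\in\mathbb C_+$. Then $\nu$ has a positive continuous density near $x$, so $\Phi(x)=\infty$. Consequently $T(\mathcal A)=\mathcal D\cap\mathbb R\subset\mathcal A$. On $T(\mathcal A)$ both $Q$ and $m$ are positive, hence so is $x=Q(x)+m(x)$.

Every $T$-orbit in $\mathcal A$ is thus monotone and bounded below. It tends to $+\infty$ or to a fixed point. At a fixed point $m=Q=1$, so the point is $2$. Suppose $T(2)=2$. Then $\Phi(2)\le1$, and $Q'=Q\Phi/\kappa$ has a finite limit $q$ as $x\downarrow2$. But
$$Q'=1+Q'(T)\,T'/Q(T)^2\quad\text{and}\quad T'\ge1\quad\text{on }(2,\infty),$$
which gives $q\ge1+q$. So all orbits increase to $+\infty$.

On any interval contained in $\mathcal A$, the function $-m$ is nondecreasing, since it is real there and maps $\mathbb C_+$ into itself. Now suppose $x\in\mathcal A$ and $[T(x),\infty)\subset\mathcal A$. On this half-line $Q$ is positive, so $\nu$ has no mass there and $\Phi$ decreases. The half-line therefore lies in $\mathcal D$, and applying $S$ gives $[x,\infty)\subset\mathcal A$. Backward induction along orbits shows that $[x,\infty)\subset\mathcal A$ for every $x\in\mathcal A$. Finally, $\mathcal A$ is bounded below by (3.5), since $T(\mathcal A)\subset(0,\infty)$.

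(iii) We have $z_*>a$ and $Q(z_*)>0$, so $b<z_*$. On $(b,\infty)$ the function $Q$ is positive, and $S'=1-\Phi$ is strictly increasing. It remains to note that $\mathcal D\cap\mathbb R=[z_*,\infty)$. ∎

**Lemma 3.3.** *$W_{n+1}=T(W_n)$ for all large $n$.*

**Proof.** Put $e_n=v_{n+1}/v_n-m(W_n)$. For large $n$, the sequence $v$ is convex and tends to zero, so it decreases and $|e_n|\le1$. By (3.1),
$$v_n/v_{n+1}=Q(W_{n+1})-e_{n+1},\qquad\text{hence}\qquad W_n=S(W_{n+1})+o(1)e_{n+1}.$$
By (3.5) and Cauchy's estimates, $T'$ and $Q'$ are bounded near $+\infty$. Therefore $T(W_n)=W_{n+1}+o(1)e_{n+1}$, and
$$e_n=\frac1{Q(W_{n+1})-e_{n+1}}-\frac1{Q(T(W_n))}=o(1)e_{n+1}.$$
A bounded sequence with this property vanishes eventually. ∎

### 3.3. Two-cycles are repelling

The next lemma is the index-zero case of the classical Riemann–Hilbert count of zeros.

**Lemma 3.4.** *Let $\Omega$ be a Jordan domain in the Riemann sphere which coincides with $\mathbb C_+$ near a point $z_0\in\mathbb R$. Let $\Xi$ be nonconstant, continuous on $\overline\Omega$, and holomorphic in $\Omega$ and near $z_0$. Suppose that $\Xi e^{-i\theta}$ is real on $\partial\Omega$ for a continuous $\theta:\partial\Omega\to\mathbb R$. Then $\Xi e^{-i\theta}$ does not change sign, and $\Xi(z_0)\ne0$.*

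**Proof.** The Riemann map and approximation by trigonometric polynomials give a function $h$, holomorphic in $\Omega$ and continuous on $\overline\Omega$, with $|\operatorname{Im}h-\theta|<\pi/4$ on $\partial\Omega$. The image of $\Omega$ under $\Xi e^{-h}$ is open, bounded and connected. Its boundary lies in the double cone $\{|\operatorname{Im}z|\le|\operatorname{Re}z|\}$. Both components of the complement of this cone are unbounded, so the image lies in the cone, and hence in one of its two quarter-planes. This proves the first claim. A holomorphic function vanishing at $z_0$ cannot map a half-disc at $z_0$ into such a quarter-plane. ∎

**Proposition 3.5.** *If $z_0,\zeta_0\in(b,z_*)$, possibly equal, satisfy $S(z_0)=\zeta_0$ and $S(\zeta_0)=z_0$, then $S'(z_0)S'(\zeta_0)>1$.*

**Proof.** The arc $T((-\infty,a))=\{z\in\mathbb C_+:\Phi(z)=1\}$ joins $z_*$ to $\infty$ and cuts $\mathbb C_+$ into two Jordan domains. Let $\Omega$ be the one adjacent to $(-\infty,z_*)$. There $\Phi>1$, so $\zeta=S(z)\in\mathbb C_-$. We extend $Q$ and $S$ to $\overline{\mathbb C}_-$ by conjugation. Thus $Q(\zeta)$ and $S(\zeta)$ denote boundary values from below when $\zeta$ is real. Fix a real $z_1>z_*$ and set
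$$\Xi(z)=\frac{Q(z)Q(\zeta)-1}{(T(z)-\zeta)(z-z_0)(z-z_1)}.$$

*Step 1: continuity.* Define
$$\Lambda=\log Q(z)+\log Q(\zeta)=\frac{z-S(\zeta)}\kappa,\qquad\mathcal E=\int_0^1e^{\tau\Lambda}d\tau,\qquad\Psi=\frac{S(\zeta)-S(T(z))}{\zeta-T(z)}.$$
Wherever $Q(z)Q(\zeta)\ne0$,
$$\Xi=\frac{\Psi\,\mathcal E}{\kappa(z-z_0)(z-z_1)}.\tag{3.6}$$
Since $|\operatorname{Im}\Lambda|\le\pi$, we have $\mathcal E\notin(-\infty,0]$.

There are four possible singularities of $\Xi$ on $\overline\Omega$.

- If $T(z)=\zeta$, this value is real and at least $z_*$. There $S$ is holomorphic, so (3.6) removes the singularity.
- Near $z_0$ the numerator is holomorphic and vanishes at $z_0$. So $\Xi$ is holomorphic there.
- The only possible zero of $Q$ is $b$. If $Q(b)=0$, then $\zeta\to\infty$ and $Q(z)Q(\zeta)\to0$ as $z\to b$, so $\Xi\to0$.
- At infinity, $\Xi=O(1/\log|z|)$ by (3.5).

Hence $\Xi$ is continuous on $\overline\Omega$. It is real on $[b,z_*]$, where we put $\theta=0$. We now define $\theta$ on the other two boundary arcs, with limit zero at both ends of each. For $x\le a$ write $D(x)=x-2\operatorname{Re}m(x)$, which is real.

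*Step 2: the arc $z=T(x)$, $x<a$.* Here $\zeta=x$, $Q(z)=1/m(x)$ and $Q(\zeta)=x-\overline{m(x)}$. The numerator of $\Xi$ therefore equals $D(x)Q(z)$. We take
$$\theta=\pi+\arg Q(z)-\arg(T(z)-x)-\arg(z-z_0)-\arg(z-z_1),$$
with all four arguments in $[0,\pi]$. As $x\uparrow a$ they tend to $0,0,0,\pi$. As $x\to-\infty$ they tend to $\pi,0,\pi,\pi$, by (3.5). In both cases $\theta\to0$.

*Step 3: the half-line $z=x<b$.* First let $x<a$, and abbreviate $T=T(x)$, $m=m(x)$, $D=D(x)$. We have
$$\Phi(T)=1,\qquad\bar T=x-\kappa\log\bar m,\qquad\zeta=x-\kappa\log(\bar m+D).$$
Replacing the term $1$ in the first formula of (3.4) by $\Phi(T)$ gives
$$\Psi=(\zeta-\bar T)\int\frac{\nu(ds)}{|T-s|^2(\zeta-s)}=-DN,\qquad N=\kappa\int_0^1\frac{d\tau}{\bar m+\tau D}\cdot\int\frac{\nu(ds)}{|T-s|^2(\zeta-s)}.$$
The first integral in $N$ lies in $\mathbb C_-$ and the second in $\mathbb C_+$. Hence $N\notin(-\infty,0]$. By (3.6) we may take $\theta=\operatorname{Arg}N+\operatorname{Arg}\mathcal E$, with principal arguments.

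As $x\to-\infty$, (3.5) gives $D<0$, $\Psi=\kappa\Lambda/(T-\zeta)\to1$ and $\mathcal E\sim x^2/(2\log|x|)$. Thus $\theta\to0$, and $\Xi e^{-i\theta}>0$ near $-\infty$.

At the other end there are two cases.

If $Q(a)>0$, then $b=a$. As $x\uparrow a$, both $\bar m$ and $\bar m+D$ have positive limits, while $\zeta$ and $T$ have limits larger than $b$. So $N$ and $\mathcal E$ have positive limits, and $\theta\to0$.

If $Q(a)\le0$, then $Q(b)=0$ and $D(a)=Q(a)-m(a)<0$. Just to the left of $a$ we therefore have $\theta=\operatorname{Arg}\Psi+\operatorname{Arg}\mathcal E$. This formula continues $\theta$ to $[a,b)$, since there $\zeta\in\mathbb C_-$ and $T>b$, so that $\operatorname{Im}\Psi<0$ by (3.4). As $x\uparrow b$, we have $\zeta\to\infty$, $\Psi\to1$, $\operatorname{Re}\Lambda\to-\infty$ and $\mathcal E\sim-1/\Lambda$. Again $\theta\to0$.

*Step 4: conclusion.* Lemma 3.4 now gives
$$0<\Xi(z_0)=\frac{1-S'(\zeta_0)S'(z_0)}{\kappa\,(T(z_0)-\zeta_0)(z_0-z_1)}.$$
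The denominator is negative, because $T(z_0)>z_*>\zeta_0$. ∎

### 3.4. Proof of Theorem 1.1

Call $n$ *admissible* if $W_j\ge a$ and $W_{j+1}=T(W_j)$ for all $j\ge n$. Large $n$ are admissible by Lemma 3.3. For admissible $n$, (3.1) gives
$$v_{n+1}/v_n=m(W_n),\qquad v_{n-1}/v_n=Q(W_n)>0,\qquad W_{n-1}=S(W_n).\tag{3.7}$$
If also $W_n\ge z_*$, then $n-1$ is admissible and $W_{n-1}<W_n$. This cannot go on forever. So there is a largest index with $W_n<z_*$, and it is admissible. Shift it to $n=1$. Let $k\le1$ be the smallest index with $W_k<z_*$. It is admissible for the reflected sequence.

Put $K=QS'=Q-\kappa Q'$. Differentiating (3.3) gives $K(x)=x-\kappa-1/K(T(x))$ for $x>a$. For admissible $j$ with $W_j>a$, define a sequence $y^j$ supported on $[j,\infty)$ by
$$y^j_j=1,\qquad y^j_n=y^j_{n-1}/K(W_n)\quad(n>j).$$
Since $K(x)\sim x$, we have $\sum_n|W_n|(y^j_n)^2<\infty$. The recursion for $K$ gives $\mathfrak q(y^j)=K(W_j)$.

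If $W_1>a$, then $\mathfrak q(y^1)<0$. If $W_1=a$, then $\mathfrak q(y^2)=K(z_*)=0$, and $\mathfrak q(y^2+\epsilon\delta_1)=-2\epsilon+O(\epsilon^2)$. So $\mathfrak q$ has a negative direction supported on $[1,\infty)$. By reflection it has one supported on $(-\infty,k]$.

If $k\le-1$, these two directions are $\mathfrak q$-orthogonal, contradicting (3.2).

If $k=0$, then (3.7) and its reflection give $W_0=S(W_1)$, $W_1=S(W_0)$ and $Q(W_0)Q(W_1)=1$. By Lemma 3.2(iii), both $W_0$ and $W_1$ exceed $a$, and so lie in $(b,z_*)$. On the span of $y^1$ and its counterpart on $(-\infty,0]$, the form $\mathfrak q$ has matrix
$$\begin{pmatrix}K(W_1)&-1\\-1&K(W_0)\end{pmatrix}.$$
The diagonal entries are negative. The determinant equals $S'(W_0)S'(W_1)-1$, which is positive by Proposition 3.5. This again contradicts (3.2).

Hence $k=1$ and $W_{1\pm n}=T^n(W_1)$, which is strictly increasing in $n\ge0$. Equation (3.1) at the center reads $W_1=2m(W_1)$. It has at most one solution in $[a,\infty)$, since $m$ is nonincreasing. ∎

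## 4. Construction of $\Gamma$

### 4.1. Capitals and regular fields

Lemma 6.1 will provide $\beta\in(0,1/5)$ depending only on $d$. Fix $0<\varepsilon\le\beta/(100d)$. We use two known bounds:
$$\lambda(V)\le-\chi+\varrho\log\mathcal L(V),\qquad\lambda(V)\le C_d/R^2+\sup_x\lambda_{B_R(x)}(V).\tag{4.1}$$
The first is [7, Lemma 3.1], for $\varrho<\infty$. The second, for bounded $V$, is [2, Lemma 4.6]; see also [7, Lemma 7.1].

If $\varrho=\infty$, put $R=0$ and $\delta=1/2$. If $\varrho<\infty$, decrease $\varepsilon$ so that
$$6\varepsilon<q_0:=e^{-(\chi+1)/\varrho},\qquad\varrho\log(1-\varepsilon)\ge-1.$$
Then choose $R\in\mathbb N$ with $C_d/R^2\le\varrho\varepsilon/4$, and put $\delta=\varrho\varepsilon/10$. In this case (1.1) and monotonicity give
$$e^{(\psi(qs)-\psi(s))/\varrho}\to q\quad\text{as }s\to\infty,\text{ uniformly in }q\in(0,2].\tag{4.2}$$

From now on,
$$s=d\log L,\qquad E=\psi((1-\varepsilon/2)s)-\chi,\qquad M_n(z)=s^{-1}\sum_{x\in B_n(z)}\eta(x).$$
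Note that $E\to\infty$ and $E=L^{o(1)}$. For fixed $n$ and $q>0$,
$$\mathrm{Prob}(M_n(z)\ge q)=L^{-dq+o(1)}.\tag{4.3}$$

Adapting a notion of [7], call $z$ a *capital* if $M_{2R}(z)\ge1-\varepsilon$ and $z$ is the strict maximum of $\eta$ in $B_{4R}(z)$. Let $\Gamma$ be the set of capitals in $B_L$, and $\Gamma^+=\{z\in\Gamma:\lambda_z\ge E-\delta\}$.

Fix a large $A$. A site $x$ is *bad* if $x\in B_L$ and $|\xi(x)|>A$, and *good* otherwise. For $d=1$, call $z$ *tame* if $\log(1+\xi^-)\le L^{1/3}$ on $B_{5r}(z)$. For $d\ge2$ every site is tame. Paths and connectedness refer to nearest neighbors, while $*$-connectedness allows all steps of maximum norm one.

We call $\eta$ *regular* at scale $L$ if:

- **(R1)** $M_{5R}\le1+4\varepsilon$ on $B_{2L}$, $|\Gamma|\le L^{5d\varepsilon}$, and $h_L\le L/2$.
- **(R2)** The points of $\Gamma$ are tame, and are at distance at least $L^{4/5}$ from the origin and from each other. There is no capital in $B_{L+10r}\setminus B_{L-10r}$.
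- **(R3)** Every $*$-connected set of $n\ge r$ sites contains at most $n/10$ bad sites.

For large $L$,
$$\mathrm{Prob}(\eta\text{ is not regular})\le L^{-3d\varepsilon}.\tag{4.4}$$
Indeed, (R1) and the distance conditions follow from (4.3), the moment assumption and first moment bounds. For pairs of capitals, note that their boxes of radius $2R$ are disjoint.

A given site fails to be tame with probability $O(rL^{-1/3})$. This event is decreasing, so by Harris' inequality $\Gamma$ contains such a site with probability at most $L^{\varepsilon-1/3+o(1)}$.

Finally, the number of $*$-connected sets of size $n$ through a given site grows at most exponentially. So for large $A$, (R3) fails with probability at most $|B_L|e^{-r}$.

Thus, almost surely, $\eta$ is regular at all large scales. All deterministic statements below concern regular fields and large $L$.

### 4.2. The spectral gap

Consider the bounded operators
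$$H=\Delta+\xi1_{B_L},\qquad\tilde H=\Delta+\tilde\xi,\qquad\text{where }\tilde\xi=\xi1_{B_L\setminus\Gamma}.$$
Note that $\xi>0$ on $\Gamma$.

**Lemma 4.1.** *$\tilde H\le E-2\delta$.*

**Proof.** If $\varrho=\infty$, then $\tilde\xi\le\psi((1-\varepsilon)s)$, and (1.1) applies.

Let $\varrho<\infty$. By the second bound in (4.1), it suffices to show that, uniformly in $x$,
$$\lambda_{B_R(x)}(\tilde\xi)\le\psi(s)-\chi+\varrho\log(1-\varepsilon)+o(1).$$
If $\eta<q_0s$ on $B_R(x)\cap B_L$, the potential itself obeys this bound. If $M_R(x)<1-\varepsilon$, use (4.1) and (4.2).

Otherwise let $z$ maximize $\eta$ in $B_R(x)$. By (R1), $\eta\le5\varepsilon s<\eta(z)$ on $B_{5R}(x)\setminus B_R(x)$. So $z$ is a capital, and $z\in\Gamma$ by (R2). The sum of $\eta/s$ over $B_R(x)\setminus\{z\}$ is at most $1+4\varepsilon-q_0<1-\varepsilon$. Hence (4.1) and (4.2) apply again. ∎

For $\mu\in[E-\delta,L]$, let $G=G_\mu$ be the kernel of $(\mu-\tilde H)^{-1}$, and let $G^D$ be its Dirichlet version in $D$. Then $0\le G^D\le G\le1/\delta$. The affine functions announced in Section 2 are defined by
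$$\mu_z=\max(\lambda_z,E)+1/L,\qquad c_z=-\log G_{\mu_z}(0,z).$$

### 4.3. Good paths and the total mass

**Lemma 4.2.** *Let $d\ge2$. There is a set $\mathcal C$ of good sites with the following properties.*

(a) *The components of its complement have diameter less than $r$. Every connected set of good sites of diameter at least $r$ lies in $\mathcal C$.*

(b) *Any $x,y\in\mathcal C$ are joined in $\mathcal C$ by a path of at most $C_0(|x-y|+r)$ steps, staying within distance $r$ of a shortest lattice path. Here $C_0$ depends only on $d$.*

**Proof.** By (R3), each $*$-cluster $K$ of bad sites has fewer than $r$ sites. Let $\hat K$ be the complement of the infinite component of $K^c$. It has diameter less than $r$. Let $B_1(K)$ be the 1-neighborhood of $K$. The set $\partial K=B_1(K)\setminus\hat K$ is connected, by Kesten's boundary lemma; see [13].

Put $\mathcal C=(\bigcup_K\hat K)^c$. Suppose that $\partial K$ meets $\hat K'$ for another cluster $K'$. The connected set $B_1(K)$ avoids $K'$, so it lies in $\hat K'$, and $\hat K\subsetneq\hat K'$. Thus $\partial K\subset\mathcal C$ whenever $\hat K$ is maximal. A path can enter or leave $\hat K$ only by an edge between $K$ and $\partial K$. This proves (a).

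For (b), take a shortest path $\pi$, and bypass along $\partial K$ each maximal $\hat K$ that it meets. By (R3), $\pi$ and the clusters that it meets have at most $\max(r,2|\pi|)$ sites in total. The new path lies in the 1-neighborhood of these sites, and we erase its loops. ∎

**Lemma 4.3.** *For each $\gamma\in(0,1)$, almost surely, for large $t$,*
$$t^{-1}\log U(t)\ge\psi((1-\gamma)d\log t)-\chi-\gamma.\tag{4.5}$$
*Paths with at least $t^{1+\gamma}$ jumps contribute at most one to $U(t)$. Under (F), the same holds with $t\log^2t$ in place of $t^{1+\gamma}$.*

**Proof.** Paths with $n$ jumps contribute at most $e^{th_n}(2d\,e\,t/n)^n$. Almost surely $h_n\le n^{o(1)}$, and under (F) $h_n=o(\log n)$. So $th_n\le n$ in the stated ranges, and the last two claims follow.

For (4.5), work at the dyadic scale $N$ with $t^{1-\gamma/4}\le N<2t^{1-\gamma/4}$. Choose $R'$ with $\lambda_{B_{R'}}(V_\varrho)>-\chi-\gamma/2$, and put $p=e^{V_\varrho/\varrho}$. For $\varrho=\infty$ take $R'=0$ and $p=\delta_0$. The event
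$$\eta(z+\cdot)\ge(1-\gamma/2)(d\log N)\,p\quad\text{on }B_{R'}$$
has probability at least $N^{-d(1-\gamma/2)}$. For large $t$ it implies
$$\lambda:=\lambda_{B_{R'}(z)}(\xi)\ge\psi((1-\gamma)d\log t)-\chi-\gamma/2.$$

For $d\ge2$, require also a good path of diameter $\lfloor\log^2N\rfloor$ starting from $z+(R'+1)e_1$ in the half-space $\{x_1>z_1+R'\}$. This is independent of the first event. Its probability is bounded below if $A$ is large, since the half-space then percolates. There are $N^{d-o(1)}$ independent trials in $B_{N/2}$. So almost surely one succeeds for every large $N$.

Join the origin to a maximum point of the principal eigenfunction in $B_{R'}(z)$ by a path $(x_i)$ with $n=O(N)$ steps and $\sum_i\log(1+\xi^-(x_i))=O(N)$. For $d=1$ this is possible by the law of large numbers. For $d\ge2$, go first to a fixed site of an infinite cluster of $\{|\xi|\le A\}$, and then use Lemma 4.2.

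Following this path with holding times at most $1/n$ has Feynman–Kac weight at least $\prod_i(n+2d+\xi^-(x_i))^{-1}\ge e^{-o(t)}$. The remaining time contributes a factor of at least $e^{(t-1)\lambda}$. ∎

Put $\hat u(t,\cdot)=e^{tH}\delta_0$. The bound on paths with many jumps applies to $\hat u$ as well. Taking $\gamma$ small, we obtain, almost surely for large $t$,
$$U(t)\ge e^{t(E+\delta)},\qquad\|u(t,\cdot)-\hat u(t,\cdot)\|_1\le2,\qquad\sum_{x\notin B_L}\hat u(t,x)\le1.\tag{4.6}$$

## 5. Exponential decay and spectral bounds

### 5.1. The Green function

The strong Markov property and the equation $(\mu-\tilde H)G(y,\cdot)=\delta_y$ give
$$G(x,z)G(z,y)\le G(z,z)G(x,y),\tag{5.1}$$
$$G(y,x')\le(\mu+2d+\tilde\xi^-(x))\,G(y,x)\qquad(x'\sim x),\tag{5.2}$$
$$G(y,x)=\sum_{a\in D,\ a'\notin D,\ a\sim a'}G^D(x,a)G(y,a')\qquad(x\in D,\ y\notin D).\tag{5.3}$$

**Lemma 5.1.** *We have $G_\mu(x,y)\le Ce^{-c|x-y|}$. If $|x-y|\ge r$, then $G_\mu(x,y)\le\mu^{-|x-y|/4}$.*

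**Proof.** We use the method of Combes and Thomas [4]. For bounded $f$, the symmetric part of $e^f\tilde He^{-f}$ is $\tilde H+P_f$, where $P_f$ has entries $\cosh(f(a)-f(a'))-1$ on edges. If $\tilde H+P_f\le\mu-\delta/2$, then
$$G(x,y)\le(2/\delta)e^{-|f(x)-f(y)|}.$$
A truncation of $f=c|\cdot-y|$, with $c$ small, gives the first bound.

For the second, let $\mathsf d(a)$ be the least number of edges with two good endpoints on a path from $y$ to $a$. Take $f=\frac12\log\mu\cdot\min(\mathsf d,\mathsf d(x))$. Then $P_f\le2d\sqrt\mu\,1_{\rm good}$.

Lemma 4.1 implies $\tilde\xi\le\mu+2d$. So we have both
$$\mu-\tilde H\ge\delta\qquad\text{and}\qquad\mu-\tilde H\ge(\mu-A)1_{\rm good}-2d.$$
A fixed convex combination gives $\mu-\tilde H\ge\delta/2+c(\mu-A)1_{\rm good}$, which dominates $\delta/2+P_f$ since $\mu$ is large. Finally, (R3) gives $\mathsf d(x)\ge\frac34|x-y|$. ∎

### 5.2. Proof of Proposition 2.1

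Let $H_z$ be the Dirichlet restriction of $H$ to $B_r(z)$. Let $\phi$ be an eigenfunction of $H$, or of $H_z$ with $z\in\Gamma$, with eigenvalue $\lambda\ge E-\delta$. Solve its equation off $\Gamma$ with the Dirichlet Green function. Lemma 5.1 gives
$$|\phi(x)|\le C\sum_{y\in\Gamma}|\phi(y)|e^{-c|x-y|}.\tag{5.4}$$
This proves the bound on $\phi_z$. Below, powers of $L$ are absorbed into $e^{-cr}$.

The operator $H-\tilde H$ has rank $|\Gamma|$. So the spectrum of $H$ above $E$ consists of at most $|\Gamma|$ eigenvalues. Likewise, all eigenvalues of $H_z$ other than $\lambda_z$ are at most $E-2\delta$.

Let $\phi$ be a normalized eigenfunction of $H$ with eigenvalue $\lambda>E$. By (5.4), its norm outside the boxes $B_r(z)$, $z\in\Gamma$, is at most $e^{-cr}$, and
$$\|(H_z-\lambda)(\phi1_{B_r(z)})\|_2\le e^{-cr}.\tag{5.5}$$
Hence $\phi$ lies within $e^{-cr}$ of $\mathcal V=\operatorname{span}\{\phi_z:z\in\Gamma^+\}$.

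Each such $\phi$ enters $\hat u(t,\cdot)$ with a coefficient of modulus at most $2U(t)$. The rest of the spectrum contributes at most $e^{tE}\le e^{-\delta t}U(t)$ in $\ell^2$. By (4.6) and Cauchy–Schwarz on $B_L$, the function $u(t,\cdot)$ lies within $e^{-cr}U(t)$ of $\mathcal V$ in $\ell^1$. Evaluation at $z\in\Gamma^+$ identifies the coefficients up to the same error. This proves (2.1). ∎

### 5.3. Proof of Proposition 2.2

We first show that
$$e^{\ell_z(t)}\le L^2U(t)\qquad\text{for all }z\in\Gamma.\tag{5.6}$$
For $\lambda_z<E$ this follows from (4.6). Otherwise, let $\tilde p_\tau$ be the kernel of $e^{\tau\tilde H}$. For $\tau\le t$, the Markov property gives
$$2U(t)\ge\tilde p_\tau(0,z)\,e^{(t-\tau)\lambda_z}/\|\phi_z\|_\infty.$$
In $e^{\ell_z(t)}=\int_0^\infty e^{(t-\tau)\mu_z}\tilde p_\tau(0,z)\,d\tau$, the part $\tau\le t$ is therefore at most $CtU(t)$. The remainder is at most $e^{tE}/\delta$ by Lemma 4.1. This proves (5.6).

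For the opposite bound we sort paths by the best capital they visit, in the spirit of [3, 9]. Enumerate $\Gamma=\{z_1,z_2,\dots\}$ so that $\mu_k=\mu_{z_k}$ is nondecreasing, and put
$$H^k=\tilde H+\sum_{j\le k}\xi(z_j)1_{\{z_j\}}.$$
The estimates (5.4) and (5.5) hold for $H^k$ with $\{z_1,\dots,z_k\}$ in place of $\Gamma$. So each eigenvalue of $H^k$ above $E$ is at most $\max_{j\le k}\lambda_{z_j}+e^{-cr}$. Hence $H^k\le\mu_k-1/(2L)$.

Fix $k$. For $j\le k$ put $\mathsf G^j=(\mu_k-H^j)^{-1}$, whose entries are at most $2L$. With $z=z_j$, the resolvent identity and (5.1) give
$$\mathsf G^j(x,y)=\mathsf G^{j-1}(x,y)+\xi(z)\big(1+\xi(z)\mathsf G^j(z,z)\big)\mathsf G^{j-1}(x,z)\mathsf G^{j-1}(z,y)\le L^5\mathsf G^{j-1}(x,y).$$
Thus $\mathsf G^k\le L^{5|\Gamma|}G_{\mu_k}$.

The kernel $p^k_\tau$ of $e^{\tau H^k}$ satisfies $p^k_{\tau+\tau'}(z_k,x)\ge e^{-2d\tau'}p^k_\tau(z_k,x)$. Integrating in $\tau'$ gives
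$$p^k_\tau(z_k,x)\le(\mu_k+2d)e^{\tau\mu_k}\mathsf G^k(z_k,x).$$
Apply Duhamel's formula to each difference $p^k-p^{k-1}$, and use $p^{k-1}\le p^k$ and Lemma 5.1:
$$\begin{aligned}\hat u(t,x)&\le\tilde p_t(0,x)+\sum_k\xi(z_k)\int_0^tp^k_\tau(0,z_k)\,p^k_{t-\tau}(z_k,x)\,d\tau\\&\le e^{tE}+L^{10|\Gamma|+5}\sum_{y\in\Gamma}e^{\ell_y(t)-c|x-y|}.\end{aligned}$$
Take $x=z\in\Gamma_t^*$. By (4.6), (5.6), (R1) and (R2), all terms except $y=z$ add up to $o(U(t)/L)$. Hence
$$e^{\ell_z(t)}\ge L^{-10|\Gamma|-7}U(t)\ge e^{-\sqrt L}U(t).\qquad∎$$

## 6. Level sets of the travel cost

### 6.1. A Harnack inequality

For $d\ge2$ there is $C_1$, depending only on $d$, such that
$$G(y,x)\le\mu^{C_1(|x-x^*|+r)}G(y,x^*)\qquad(x^*\in\mathcal C,\ |x-y|\ge r).\tag{6.1}$$
For $x\in\mathcal C$ this follows from Lemma 4.2(b) and (5.2), since each step costs at most $\mu^2$. Otherwise, first apply (5.3) to the component of $x$ in $\mathcal C^c$. This costs a factor of at most $2dr^d/\delta\le\mu^r$.

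In any dimension, let $\Sigma_z=\{x:|x-z|=5r\}$ and
$$g_\mu(z)=-\log\max_{x\in\Sigma_z}G_\mu(0,x).$$
Pick $z^*\in\Sigma_z$, with $z^*\in\mathcal C$ if $d\ge2$. Write $X\lesssim Y$ if $X\le e^{CL^{2/5}}Y$, and $X\simeq Y$ if this holds in both directions. For tame $z$,
$$G(y,x)\lesssim G(y,z^*)\qquad(x\in B_{5r}(z),\ |x-y|\ge r).\tag{6.2}$$
This follows from (6.1) if $d\ge2$, and from (5.2) if $d=1$.

### 6.2. Thin level sets

The next lemma is an analogue of the annular decay of balls in doubling geodesic spaces; see Tessera [12].

**Lemma 6.1.** *There is $\beta\in(0,1/5)$, depending only on $d$, such that for all $\mu\in[E,L]$ and $a\in\mathbb R$,*
$$\big|\{z\in B_L:|g_\mu(z)-a|\le3\sqrt L\}\big|\le L^{d-\beta}.$$

**Proof.** It suffices to bound the part $\mathcal N$ of this set outside $B_{L^{4/5}}$.

For $d=1$, apply (5.3) to a half-line. Lemma 5.1 gives $g_\mu(z+n)\ge g_\mu(z)+n$ for $z>5r$ and $n>r$, and symmetrically on the negative axis. Hence $|\mathcal N|=O(\sqrt L)$.

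Let $d\ge2$, $z\in\mathcal N$ and $L^{2/3}\le n\le L^{3/4}$. Let $x\in\Sigma_z$ attain the maximum defining $g_\mu(z)$. By (5.3) for $B_{n-1}(x)$ and Lemma 5.1, some $y$ with $|y-x|=n$ satisfies $G(0,y)\ge\mu^{n/5}G(0,x)$. If $|z'-y|\le n/(20C_1)$, then (6.1) gives
$$g_\mu(z')\le g_\mu(z)-\tfrac n{10}\log\mu,$$
so $z'\notin\mathcal N$.

Fix an odd integer $k\ge200(C_1+1)$. Take a cube whose side $l$ is a power of $k$ in $[8L^{2/3},L^{3/4}]$, and divide it into $k^d$ equal subcubes. At least one of them misses $\mathcal N$. Indeed, if the central one contains some $z\in\mathcal N$, apply the preceding paragraph with $n=\lceil l/8\rceil$ and take the subcube containing $y$.

Iterating over these scales gives
$$|\mathcal N|\le CL^d(1-k^{-d})^{(\log_kL)/12}.$$
The exponent gained depends only on $d$. ∎

### 6.3. Removing one island

For $z\in\Gamma$, define the local part $\sigma_z$ of the travel cost by
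$$e^{-\sigma_z}=\max_{|a-z|=r}G_{\mu_z}^{B_r(z)}(z,a).$$
It accounts for any very negative values of $\xi$ surrounding the island. By (R2), both $\mu_z$ and $\sigma_z$ depend only on $\eta(z+\cdot)$ restricted to $B_r$.

**Lemma 6.2.** (a) *For $z\in\Gamma$, $c_z=g_{\mu_z}(z)+\sigma_z+O(L^{2/5})$.*

(b) *Let $\eta,\eta'$ be regular fields that agree off $B_r(z)$, and let $z$ be tame for both. Then their Green functions satisfy $G_\mu(x,y)\simeq G'_\mu(x,y)$ for $x,y\notin B_{4r}(z)$.*

**Proof.** (a) By (5.3) for $B_r(z)$ and (6.2),
$$G(0,z)\lesssim e^{-\sigma_z}G(0,z^*)\le e^{-\sigma_z-g_{\mu_z}(z)}.$$
Conversely, (5.1) gives $G(0,z)\ge\delta G(0,z^*)G(z,z^*)$. By (6.2), $e^{-g_{\mu_z}(z)}\lesssim G(0,z^*)$ and $e^{-\sigma_z}\lesssim G(z,z^*)$.

(b) The two potentials $\tilde\xi,\tilde\xi'$ agree off $D=B_{2r}(z)$, so $G^{D^c}\le G'$. Decomposing at the first entrance into $D$ and the last exit from it gives
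$$G(x,y)\le G'(x,y)+Cr^{2d}\max_{a,a'\in B_{2r+1}(z)}G'(x,a)G'(a',y).$$
By (6.2) and (5.1) for $\eta'$, the maximum is $\lesssim G'(x,z^*)G'(z^*,y)\lesssim G'(x,y)$. Now exchange the two fields. ∎

### 6.4. Proof of Proposition 2.3

Suppose that $\eta$ is regular and that three sites are nearly tied at some time. Label them $y_1,z,y_2$ so that
$$\mu_z=\theta\mu_{y_1}+(1-\theta)\mu_{y_2},\qquad\theta\in[0,1].$$
Take $\theta=0$ if the three slopes coincide, so that $\theta$ is always a function of the slopes. Eliminating the time gives
$$|c_z-\theta c_{y_1}-(1-\theta)c_{y_2}|\le2\sqrt L.$$
Call this event $\mathcal T_z$. We bound $\sum_{z\in B_L}\mathrm{Prob}(\mathcal T_z)$.

Let $\eta'$ and $\omega$ be independent i.i.d. exponential fields on $\mathbb Z^d$ and $B_r$, respectively. For the term with index $z$, realize $\eta$ as $\omega(\cdot-z)$ on $B_r(z)$ and as $\eta'$ elsewhere. On $\mathcal T_z$, the origin is a capital for $\omega$, which has probability at most $L^{-d(1-\varepsilon)+o(1)}$. Moreover, $\mu_z=\mu(\omega)$ and $\sigma_z=\sigma(\omega)$ for functions that do not depend on $z$.

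The event that $\eta'$ is not regular, or that $z$ is not tame for $\eta'$, is independent of $\omega$. Its probability is at most $2L^{-3d\varepsilon}$. Outside this event, $y_1$ and $y_2$ belong to $\Gamma'$ with unchanged slopes, and Lemma 6.2 gives
$$\big|g'_{\mu(\omega)}(z)+\sigma(\omega)-\theta c'_{y_1}-(1-\theta)c'_{y_2}\big|\le3\sqrt L.$$
Given $\omega$, $\eta'$, $y_1$ and $y_2$, only the first term depends on $z$. By Lemma 6.1, at most $|\Gamma'|^2L^{d-\beta}$ sites $z$ satisfy such an inequality. Therefore
$$\sum_z\mathrm{Prob}(\mathcal T_z)\le L^{-d(1-\varepsilon)+o(1)}\big(L^{d-\beta+10d\varepsilon}+L^{d-3d\varepsilon}\big)\le L^{-d\varepsilon}.$$
Together with (4.4), this proves the first claim.

For two sites and deterministic $\tau$, apply the same argument to the inequality $|c_z-c_y-\tau(\mu_z-\mu_y)|\le2\sqrt L$. ∎

## 7. Shape of the potential and of the solution

We prove Proposition 2.4. By the tail estimate behind (4.3) and the Borel–Cantelli lemma along dyadic times, the following hold almost surely for each fixed $R'$, each small $\gamma>0$ and all large $t$. They concern boxes of radius $R'$ centered in $B_{t^{1+\gamma}}$.

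- **(a)** In each box, $\sum\eta\le(1+2\gamma)d\log t$.
- **(b)** Boxes with $\sum\eta\ge(1-\gamma)d\log t$ are at distance at least $t^{1-4\gamma}$ from the origin and, if disjoint, from each other.

Take any sequence $t\to\infty$ and $z=z_t\in\Gamma_t^*$. Since $u(t,z)>1$, Lemma 4.3 gives $|z|\le t^{1+o(1)}$, and $|z|\le t\log^2t$ under (F). Proposition 2.2, the bound $G\le1/\delta$ and (4.6) give
$$\lambda_z\ge t^{-1}\log U(t)-o(1).\tag{7.1}$$

*The case $\varrho<\infty$.* Put $\hat h=\psi(d\log t)$. By (4.5) and (7.1), $\lambda_z\ge\hat h-\chi-o(1)$. By (a), $\xi-\hat h\le o(1)$ on $B_r(z)$.

Pass to a subsequence along which $\xi(z+\cdot)-\hat h\to V$ pointwise and $\phi_z(z+\cdot)\to\phi$ in $\ell^1$. The latter is possible by the uniform exponential decay. By (a) and (4.2), $\mathcal L(V)\le1$. Fatou's lemma gives
$$\langle(\Delta+V)\phi,\phi\rangle\ge-\chi\|\phi\|_2^2.$$
So $V$ is a maximizer in (1.2), and $\phi$ is its principal eigenfunction. By Theorem 1.1, $V=V_\varrho(\cdot-x_0)$ for some $x_0$.

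Since $V(x_0)\ge-\chi$, we have $\eta(z+x_0)>5\varepsilon s$ eventually. If $|x_0|>4R$, this site and $B_{2R}(z)$ together would have $\sum\eta\ge(1+4\varepsilon)d\log t$, contradicting (a). Hence $|x_0|\le4R$. As $z$ is a capital, $V(x_0)\le V(0)$. Thus $x_0=0$ and $\phi=w_\varrho$.

This proves the convergence of $\phi_z$ and assertion (iii), using (1.3) under (F). Since $\mathcal L(V_\varrho)=1$, the box $B_{R'}(z)$ qualifies in (b) once $R'$ is large. Assertion (ii) follows, because boxes around distinct capitals are disjoint by (R2).

*The case $\varrho=\infty$.* On $B_r(z)\setminus\{z\}$ we have $\xi\le\psi((1-\varepsilon)s)$, which lies below $\lambda_z$ by a diverging amount. The eigenvalue equation and the uniform decay give
$$\phi_z(z+\cdot)\to\delta_0\ \text{ in }\ell^1,\qquad\xi(z)=\lambda_z+2d+o(1).$$
This also proves the first part of (iii).

By (4.5), (7.1) and (1.1), $\eta(z)\ge(1-\gamma)d\log t$ eventually, for each $\gamma>0$. So (b) gives (ii).

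Under (F), (1.3) and (7.1) give
$$h_t-o(1)\le\xi(z)\le h_{t\log^2t}=h_t+o(1),$$
where the last step uses $\psi(s+\log s)-\psi(s)\to0$. This completes (iii). ∎
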